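\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[A dimension-free density gap]{Solutions to the Bernoulli problem with small density\\ are flat, uniformly in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

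\begin{abstract}
We find an absolute constant $\eps_0>0$ such that, in every dimension, an entire solution to the Bernoulli (or one-phase) problem whose positivity set has density at most $\frac12+\eps_0$ is a half-space solution. No assumption is made on the Morse index or on the topology. The same holds for cones, so that minimizers are regular wherever their density is at most $\frac12+\eps_0$. We also prove the corresponding statement for minimal submanifolds: the density threshold in Allard's theorem, and the volume gap for minimal submanifolds of spheres, depend neither on the dimension nor on the codimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $D\subset\R^n$ be open, $n\ge2$. A continuous function $u:D\to[0,\infty)$ is a \emph{classical solution} to the Bernoulli problem if $\{u>0\}$ is locally a smooth domain, $u$ is smooth up to its boundary, and
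\begin{equation}\label{eq:B}
\Delta u=0\quad\text{in }\{u>0\},\qquad |\nabla u|=1\quad\text{on }\partial\{u>0\}\cap D.
\end{equation}
These are the Euler--Lagrange equations of the functional $\int|\nabla u|^2+\mathbf 1_{\{u>0\}}$ of Alt and Caffarelli \cite{AC81}. The basic examples are the \emph{half-space solutions} $(e\cdot x-b)_+$, with $|e|=1$. For a solution defined in all of $\R^n$, we consider its \emph{density}
\[
\theta(u):=\limsup_{R\to\infty}\frac{|\{u>0\}\cap B_R|}{|B_R|}.
\]
If the free boundary is nonempty, then $\frac12\le\theta(u)\le1$ by Weiss's monotonicity formula.

In low dimensions, the entire solutions of finite Morse index are now completely understood. Fern\'andez-Real, Florit-Simon and Serra \cite{FFS26} proved that they are axially symmetric whenever stable solutions are flat. This is the case for $n\le6$, by \cite{CFFS25,FS26,LZ26} and the classification of cones in \cite{JS15,OAI26}. Liu, Wang, Wei and Yang \cite{LWWY26} then proved that the two-ended example is unique; see also \cite{BK26}. In particular, for $3\le n\le6$, a finite index solution with a nonempty free boundary is a half-space solution or has density one.

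This picture breaks down for $n\ge7$. There are then singular minimizing cones \cite{DJ09}, and smooth entire minimizers asymptotic to them \cite{DJS22}, with density strictly between $\frac12$ and $1$. More cones appear as the dimension grows \cite{FTW26,FTZ26}. Unstable ones are already abundant in $\R^3$ \cite{HKM25}, and no list of solutions is to be expected. It is asked in \cite{FFS26} which conditions, other than finite index, force a rigid structure.

The goal of this article is to give one such condition which holds uniformly in all dimensions: nonflat solutions stay a definite distance away from the density $\frac12$. For each fixed $n$, the existence of some gap $\eps(n)>0$ is a standard consequence of compactness and of the regularity of flat free boundaries \cite{AC81,DS11}. That argument gives no information on $\eps(n)$ as $n\to\infty$.

The same question has a long history for minimal submanifolds, where the gap is the threshold in Allard's theorem \cite{All72}. Cheng, Li and Yau \cite{CLY84} gave an explicit gap, which tends to zero with the dimension. Ilmanen and White \cite{IW15} proved the sharp bound $\sqrt2$ for area-minimizing hypercones with an isolated singularity, provided that they are topologically nontrivial. For sharp results in low dimensions see \cite{MN14,BW24}. We are not aware of an earlier bound that is uniform in the dimension and free of such hypotheses, in either problem.

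\subsection{Main results}
Throughout the paper, an \emph{absolute} constant is one that depends on nothing; in particular, not on the dimension. We treat entire solutions and cones at the same time.

\begin{definition}\label{def:global}
A continuous function $u:\R^n\to[0,\infty)$, $n\ge2$, is a \emph{global solution} if one of the following holds:
\begin{itemize}
\item[(E)] $u$ is a classical solution in $\R^n$, with nonempty free boundary;
\item[(C)] $u$ is one-homogeneous and is a classical solution in $\R^n\setminus\{0\}$, with nonempty free boundary there.
\end{itemize}
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $\eps_0>0$ such that, for every $n\ge2$, every global solution in $\R^n$ with $\theta(u)\le\frac12+\eps_0$ is a half-space solution.
\end{theorem}

It gives a regularity criterion with an absolute threshold.

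\begin{theorem}\label{thm:min}
Let $u$ be a nonnegative local minimizer of the Alt--Caffarelli functional in an open subset of $\R^n$, and let $x_0$ be a free boundary point. If
\[
\lim_{r\to0}\frac{|\{u>0\}\cap B_r(x_0)|}{|B_r|}\le\frac12+\eps_0,
\]
then the free boundary is smooth near $x_0$.
\end{theorem}

One step of the proof is a Liouville theorem with an explicit constant.

\begin{theorem}\label{thm:grad}
Let $u$ be a global solution in $\R^n$. If $|\nabla u|^2\ge1-10^{-3}$ in $\{u>0\}$, then $D^2u\equiv0$ in $\{u>0\}$.
\end{theorem}

In the last section we prove the counterpart of these results for minimal submanifolds. We write $\omega_m$ for the volume of the unit ball of $\R^m$.

\begin{theorem}\label{thm:minimal}
There is an absolute constant $\eps_1>0$ such that the following hold, in every dimension and codimension.
\begin{enumerate}
\item[(a)] If $M^m\subset\R^N$ is a nonempty, properly immersed minimal submanifold without boundary, other than a single plane, then
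\[
\Theta(M):=\lim_{R\to\infty}\frac{|M\cap B_R|}{\omega_mR^m}\ge1+\frac{11}{192}.
\]
\item[(b)] If $\Sigma^k\subset\Sph^{N-1}$ is a closed connected minimal submanifold which is not totally geodesic, then $|\Sigma|\ge(1+\eps_1)|\Sph^k|$.
\item[(c)] A stationary integral varifold is smooth near every point of its support where the density is less than $1+\eps_1$. For the boundary of a perimeter minimizing set, $\eps_1$ can be replaced by $\frac{11}{192}$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not obtain the optimal constants. Our $\eps_0$ is computable but extremely small. The optimal $\eps_1$ is at most $\sqrt2-1$, because of the Simons cones (see \cite{IW15}). Our results also do not address the existence of many solutions of finite topology in $\R^3$, which is anticipated in \cite{FFS26}.
\end{remark}

Let us describe the proof of Theorem~\ref{thm:main}. Schauder estimates, Sobolev inequalities and covering arguments all lose constants with the dimension, so none of them can be used quantitatively. In Section~\ref{sec:point} we rely instead on the maximum principle, applied to the Hilbert--Schmidt norm of the Hessian. It gives the universal inequality
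\[
u^2|D^2u|^2\le3\,(1-|\nabla u|^2),
\]
and then Theorem~\ref{thm:grad}. In Section~\ref{sec:density} we replace balls by Gaussians. If $\theta(u)$ is close to $\frac12$, then the positivity set has Gaussian measure close to $\frac12$ around every free boundary point, at most scales. We apply the Gaussian isoperimetric inequality twice, once to the free boundary and once to the level sets of $u$. The two resulting bounds go in opposite directions and force $1-|\nabla u|^2$ to be small on average. The Hessian inequality then makes it small at every point.

The individual tools are classical, and we credit them where they are used. The general plan, to measure Gaussian density at the scale of the largest curvature, goes back to White's proof of the local regularity theorem for mean curvature flow \cite{Whi05}, where it is carried out by compactness.

\section{Pointwise estimates}\label{sec:point}

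\subsection{Preliminaries}
In Sections~\ref{sec:point} and~\ref{sec:density}, $u$ is a global solution. We put $\Omega:=\{u>0\}$, and let $\Gamma$ be $\partial\Omega$ in case (E) and $\partial\Omega\setminus\{0\}$ in case (C). We also write
\[
d:=\dist(\,\cdot\,,\Gamma)=\dist(\,\cdot\,,\partial\Omega),\qquad v:=1-|\nabla u|^2,\qquad w:=|D^2u|=\Big(\sum_{i,j}u_{ij}^2\Big)^{1/2}.
\]
The letters $C$ and $c$ denote positive absolute constants. Constants that depend on the dimension are written $C(n)$.

We have $|\nabla u|\le1$, and hence $u\le d$. In case (E) this is \cite[Proposition A.5]{KW24}. In case (C) it follows from the maximum principle on $\Omega\cap\Sph^{n-1}$, because $|\nabla u|^2$ is subharmonic and zero-homogeneous. In $\Omega$ we have
\begin{equation}\label{eq:bochner}
\Delta v=-2w^2,\qquad|\nabla v|\le2w,\qquad\Delta w^2=2|D^3u|^2,\qquad|\nabla w^2|\le2w|D^3u|.
\end{equation}
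In particular, $w$ is smooth and subharmonic where it is positive.

The two computations in the next lemma are of the kind used by Jerison and Savin \cite{JS15}. We include them to show that the constants are absolute.

\begin{lemma}\label{lem:JS}
At the points where $w>0$, the following hold.
\begin{enumerate}
\item[(i)] On $\Gamma$, $|\nabla u\cdot\nabla w|\le3w^2$.
\item[(ii)] In case {\rm(C)}, $\Delta w\ge2|x|^{-2}w$ in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose coordinates centered at a point of $\Gamma$ in which $\nabla u=e_n$ and $(u_{ij})_{i,j<n}$ is diagonal, with entries $k_i$. Put $H:=\sum k_i=-u_{nn}$. To second order, $\Gamma$ is the graph $x_n=-\frac12\sum k_ix_i^2$. Differentiating $|\nabla u|^2=1$ once and twice along $\Gamma$, we find
\[
u_{in}=0,\qquad u_{iin}=-k_i(k_i+H)\qquad\text{for }i<n.
\]
Thus $w^2=\sum k_i^2+H^2$ and $u_{nnn}=\sum k_i(k_i+H)$. It follows that
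\[
w\,\partial_nw=\sum k_iu_{iin}-Hu_{nnn}=-\sum k_i^3-H\Big(2\sum k_i^2+H^2\Big).
\]
In absolute value, the first term is at most $w^3$ and the second is at most $2w^3$.

(ii) At a point $x\in\Omega$, choose coordinates with $e_n=x/|x|$. By homogeneity, $u_{in}=0$ and $u_{ijn}=-u_{ij}/|x|$ for all $i,j$. With $a,b,c$ ranging in $\{1,\dots,n-1\}$, this gives
\[
|D^3u|^2=\sum u_{abc}^2+3\frac{w^2}{|x|^2},\qquad|\nabla w|^2\le\sum u_{abc}^2+\frac{w^2}{|x|^2}.
\]
Since $w\Delta w=|D^3u|^2-|\nabla w|^2$, the claim follows.
\end{proof}

\subsection{A universal Hessian bound}
The following inequality is proved by Bernstein's method.

\begin{lemma}\label{lem:hess}
We have $u^2w^2\le3v$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $F:=u^2w^2+3|\nabla u|^2$. We must show that $F\le3$. By \eqref{eq:bochner} and Young's inequality,
\begin{equation}\label{eq:F}
\Delta F\ge2|\nabla u|^2w^2-8u|\nabla u|\,w|D^3u|+2u^2|D^3u|^2+6w^2\ge6\,(1-|\nabla u|^2)\,w^2\ge0.
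\end{equation}
Interior estimates give $uw\le dw\le C(n)$, so $\Lambda:=\sup_\Omega F$ is finite. Take $x_k\in\Omega$ with $F(x_k)\to\Lambda$, and set $U_k(x):=u(x_k+d(x_k)x)/d(x_k)$. These functions are harmonic and $1$-Lipschitz in $B_1$, with $0<U_k(0)\le1$. A subsequence converges locally smoothly in $B_1$ to a harmonic function $U\ge0$ with $|\nabla U|\le1$.

The quantity $F$ is scale invariant, so the corresponding function for $U$ attains its maximum $\Lambda$ at the origin. By \eqref{eq:F} for $U$ and the strong maximum principle, $(1-|\nabla U|^2)|D^2U|^2\equiv0$. On the open set $\{D^2U\ne0\}$ we then have $|\nabla U|=1$, and so $2|D^2U|^2=\Delta|\nabla U|^2=0$. Hence this set is empty, and $\Lambda=3|\nabla U|^2\le3$.
\end{proof}

\subsection{Solutions with pinched gradient}
We can now give the:

\begin{proof}[Proof of Theorem~\ref{thm:grad}]
By Lemma~\ref{lem:hess} and the assumption,
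\begin{equation}\label{eq:uw}
uw\le\sqrt{3\cdot10^{-3}}<0.055\quad\text{in }\Omega.
\end{equation}
Assume for contradiction that $w\not\equiv0$. We compare $w$ with a barrier, in a layer along $\Gamma$ whose thickness is a fraction of the curvature scale.

\medskip
\noindent{\bf Step 1. The curvature scale and the barrier.}
In case (E), take $R$ large and define, in $B_R$,
\[
\ell:=\frac{R^2-|x|^2}{\kappa},\qquad\kappa:=\max_{\overline\Omega\cap\overline{B_R}}(R^2-|x|^2)\,w,\qquad\eta:=\frac1\ell-\frac{4u}{\ell^2}-\frac{u^2}{\ell^3}.
\]
Since $w\not\equiv0$, the ratio $\kappa/R^2$ is bounded below as $R\to\infty$. Therefore $|\nabla\ell|+\ell|\Delta\ell|=o(1)$ as $R\to\infty$, uniformly in $B_R$. (Here $n$ and $u$ are fixed.) In case (C) define, in $\R^n\setminus\{0\}$,
\[
\ell:=\frac{|x|}{\kappa},\qquad\kappa:=\max_{\overline\Omega\cap\Sph^{n-1}}w,\qquad\eta:=\frac1\ell-\frac{4u}{\ell^2}.
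\]
In both cases $\ell w\le1$, with equality at some point. Let $L$ be the set of points of $\overline\Omega$ where $\ell$ is defined and $8u\le\ell$. In $L$ we have $\frac{31}{64}\le\ell\eta\le1$.

In case (E), every term in $\Delta\eta$ except one contains a derivative of $\ell$. So, for $R$ large,
\begin{equation}\label{eq:etaE}
\ell^3\Delta\eta=-2|\nabla u|^2+o(1)<0\quad\text{in }L\cap\Omega.
\end{equation}
In case (C) we have $\Delta|x|^{-1}=-(n-3)|x|^{-3}$. Since $x\cdot\nabla u=u$, also $\Delta(u|x|^{-2})=-2(n-2)u|x|^{-4}$. Hence
\begin{equation}\label{eq:etaC}
\Delta\eta-\frac{2\eta}{|x|^2}=-\frac{n-1}{|x|^2\,\ell}\Big(1-\frac{8u}{\ell}\Big)<0\quad\text{in }\{0<8u<\ell\}.
\end{equation}
Finally, on $L\cap\Gamma$,
\begin{equation}\label{eq:etaG}
\nabla u\cdot\nabla\log\eta=-\frac{4+\nabla u\cdot\nabla\ell}{\ell}<-\frac3\ell.
\end{equation}
Indeed, $\nabla u\cdot\nabla\ell$ is $o(1)$ in case (E), and it vanishes on $\Gamma$ in case (C).

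\medskip
\noindent{\bf Step 2. Conclusion.}
By \eqref{eq:uw}, $\ell w<0.44$ wherever $8u\ge\ell$. So the point where $\ell w=1$ lies in $L$, and $\mu:=\sup_Lw/\eta\ge1$. This supremum is attained at some $x_*\in L$, because $w/\eta$ tends to zero at $\partial B_R$ in case (E) and is zero-homogeneous in case (C). Note that $w(x_*)>0$. There are three possibilities.
\begin{itemize}
\item If $8u=\ell$ at $x_*$, then $\mu\le0.44\cdot\frac{64}{31}<1$, which is false.
\item If $0<8u<\ell$ at $x_*$, then $w-\mu\eta$ has a local maximum at $x_*$, where it vanishes. But its Laplacian is positive there. This follows from \eqref{eq:etaE} and $\Delta w\ge0$ in case (E), and from \eqref{eq:etaC} and Lemma~\ref{lem:JS}(ii) in case (C).
\item If $x_*\in\Gamma$, then Lemma~\ref{lem:JS}(i) gives $\nabla u\cdot\nabla\log w\ge-3w\ge-3/\ell$. By \eqref{eq:etaG}, $w/\eta$ increases strictly in the direction $\nabla u(x_*)$, which points into $L$.
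\end{itemize}
Each of them is a contradiction.
\end{proof}

\section{Solutions with small density}\label{sec:density}

In this section we show that small density implies the hypothesis of Theorem~\ref{thm:grad}. We assume throughout that
\begin{equation}\label{eq:small}
\theta(u)\le\tfrac12+\eps,\qquad0<\eps\le\tfrac1{100}.
\end{equation}
This condition is invariant under translations and under the rescalings $u(rx)/r$.

\subsection{The Gaussian monotonicity formula}
Fix a point of $\Gamma$ and take it as the origin. (In case (C), the vertex is then somewhere else.) For $t>0$, let
\[
\rho_t(x):=(2\pi t)^{-n/2}e^{-|x|^2/2t},\qquad\av f=\av f_t:=\int_\Omega f\rho_t\,dx,
\]
so that $\partial_t\rho_t=\frac12\Delta\rho_t$. We define
\[
\chi(t):=\av1,\qquad h(t):=\av{u^2},\qquad W(t):=\av{|\nabla u|^2+1}-\frac{h(t)}t,\qquad J:=x\cdot\nabla u-u.
\]
The function $W$ is Weiss's energy \cite{Wei99}, in the Gaussian form that he used for parabolic problems \cite{Wei03}.

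Integrating \eqref{eq:B} by parts gives, in the sense of distributions in $\R^n$,
\begin{equation}\label{eq:weak}
\Delta u=\cH^{n-1}|_\Gamma,\qquad\Delta u^2=2|\nabla u|^2\mathbf 1_\Omega,\qquad\Div\Big(\big((|\nabla u|^2+1)I-2\nabla u\otimes\nabla u\big)\mathbf 1_\Omega\Big)=0.
\end{equation}
In case (C) the vertex does not contribute, because $\nabla u$ is bounded and $n\ge2$. The first identity shows that $\cH^{n-1}(\Gamma\cap B_R)\le C(n)R^{n-1}$. Thus all three may be tested against functions with Gaussian decay.

\begin{lemma}\label{l:weiss}
We have $W'\ge0$, $\int_0^\infty W'\,dt\le\eps$, and
\begin{equation}\label{eq:chi}
\big|\chi(t)-\tfrac12\big|\le\eps+\sqrt{tW'(t)}\qquad\text{for all }t>0.
\end{equation}
\end{lemma}

\begin{proof}
By the second identity in \eqref{eq:weak},
\begin{equation}\label{eq:h}
h'=\av{|\nabla u|^2}=\frac1t\av{u\,x\cdot\nabla u}.
\end{equation}
In particular $0\le h(t)\le t$. Testing the third identity with $x\rho_t$, we obtain
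\[
\frac{d}{dt}\av{|\nabla u|^2+1}=\frac1{t^2}\av{(x\cdot\nabla u)^2}-\frac1t\av{|\nabla u|^2}.
\]
Combining the two, we find
\[
W'=\frac{\av{J^2}}{t^2},\qquad W-\chi=t\Big(\frac ht\Big)'=\frac{\av{uJ}}t.
\]
By the Cauchy--Schwarz inequality, $|W-\chi|\le\sqrt{tW'}$.

Since $\Gamma$ is smooth at the origin, $W(0+)=\frac12$. The integral $\int_1^T(W-\chi)\frac{dt}t=h(T)/T-h(1)$ is bounded in $T$, so $W(\infty)\le\limsup_{t\to\infty}\chi(t)$. The Gaussian is an average of uniform measures on balls, whose radii tend to infinity with $t$. Hence $\limsup_{t\to\infty}\chi(t)\le\theta(u)$. It follows that $\frac12\le W\le\frac12+\eps$, and this gives all the claims.
\end{proof}

\subsection{The gradient is close to one on average}
Let $\gamma$ be the standard Gaussian measure in $\R^n$, $\Phi$ the distribution function of the standard Gaussian in $\R$, and $\mathcal I:=\Phi'\circ\Phi^{-1}$. We use the Gaussian isoperimetric inequality of Borell and Sudakov--Tsirelson \cite{Bor75,ST74} in its two usual forms:
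\begin{itemize}
\item the Gaussian perimeter of a set $E$ is at least $\mathcal I(\gamma(E))$;
\item if $\gamma(E)=\Phi(a)$, then the $r$-neighborhood of $E$ has measure at least $\Phi(a+r)$.
\end{itemize}
By concavity, $\sqrt{2\pi}\,\mathcal I(p)\ge1-2|p-\frac12|$.

\begin{proposition}\label{prop:avg}
For every $\tau>0$ we have $\displaystyle\int_0^\tau\av v_t\,dt\le C\eps^{1/4}\tau$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:weiss} there is $T\in[\tau,2\tau]$ with $TW'(T)\le2\eps$. It is enough to bound the integral over $(0,T)$ by $C\eps^{1/4}T$, and after a rescaling we may assume $T=1$. Then \eqref{eq:chi} gives
\begin{equation}\label{eq:chi2}
\big|\chi(1)-\tfrac12\big|\le3\sqrt\eps,\qquad\int_0^1\frac{|\chi(t)-\frac12|}{\sqrt t}\,dt\le3\sqrt\eps.
\end{equation}

\medskip
\noindent{\bf Step 1. Lower bound for the mean of $u$.}
By the first identity in \eqref{eq:weak} and the isoperimetric inequality,
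\[
\frac d{dt}\av u_t=\frac12\int_\Gamma\rho_t\,d\cH^{n-1}\ge\frac{\mathcal I(\chi(t))}{2\sqrt t}.
\]
We integrate over $(0,1)$ and use \eqref{eq:chi2}, to get
\begin{equation}\label{eq:mean}
\int u\,d\gamma\ge\frac{1-3\sqrt\eps}{\sqrt{2\pi}}.
\end{equation}

\medskip
\noindent{\bf Step 2. Upper bound for the distribution of $u$.}
Write $\gamma(\{u=0\})=\Phi(a)$. By \eqref{eq:chi2}, $|a|\le C\sqrt\eps$. Since $u$ is $1$-Lipschitz, $\{u\le r\}$ contains the $r$-neighborhood of $\{u=0\}$. Therefore
\[
\psi(r):=1-\Phi(a+r)-\gamma(\{u>r\})\ge0\qquad\text{for }r>0.
\]
We have $\int_0^\infty(1-\Phi(a+r))\,dr\le(2\pi)^{-1/2}+|a|$. Together with \eqref{eq:mean}, this shows that $\int_0^\infty\psi\le C\sqrt\eps$. Also $\int_0^\infty r^2\psi\le C$, because $\psi(r)\le1-\Phi(a+r)$. Hence $\int_0^\infty r\psi\le C\eps^{1/4}$, and
\[
h(1)=\int_0^\infty2r\big(1-\Phi(a+r)-\psi(r)\big)\,dr\ge\frac12-C\eps^{1/4}.
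\]

\medskip
\noindent{\bf Step 3. Conclusion.}
By \eqref{eq:h} and \eqref{eq:chi2},
\[
\int_0^1\av v_t\,dt=\int_0^1\chi\,dt-h(1)\le\frac12+3\sqrt\eps-h(1)\le C\eps^{1/4}.\qedhere
\]
\end{proof}

\subsection{The gradient is close to one everywhere}
We first consider the points where $u$ is comparable to the distance to the free boundary. The change of center in the proof is the one behind F.-Y.~Wang's dimension-free Harnack inequality \cite{Wan97}.

\begin{lemma}\label{lem:pointwise}
There is an absolute constant $\eps_0>0$ such that, if \eqref{eq:small} holds with $\eps=\eps_0$, then $v(y)\le10^{-3}$ at every $y\in\Omega$ with $d(y)<2u(y)$.
\end{lemma}

\begin{proof}
Put $\delta:=10^{-3}$, and suppose that $v(y)>\delta$. After a rescaling and a translation, $u(y)=1$, $0\in\Gamma$, and $|y|<2$.

Fix a smooth function $\zeta:\R\to[0,1]$ supported in $[\frac12,2]$, with $\zeta(1)=1$. Then $g:=v\,\zeta(u)$, extended by zero, is smooth in $\R^n$. On its support, $w^2\le12$ by Lemma~\ref{lem:hess}. By \eqref{eq:bochner},
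\[
|\Delta g|=\big|-2w^2\zeta(u)+2\zeta'(u)\nabla u\cdot\nabla v+v\,\zeta''(u)|\nabla u|^2\big|\le C_1,
\]
with $C_1$ absolute. Let $t_1:=\delta/C_1$. For $t\le t_1$ we then have
\[
\int_\Omega v(x)\rho_t(x-y)\,dx\ge\int g(x)\rho_t(x-y)\,dx\ge g(y)-\frac{C_1t}2\ge\frac\delta2.
\]
On the other hand, since $0\le v\le1$, the Cauchy--Schwarz inequality gives
\[
\Big(\int_\Omega v(x)\rho_t(x-y)\,dx\Big)^2\le\av v_t\int\frac{\rho_t(x-y)^2}{\rho_t(x)}\,dx=\av v_t\,e^{|y|^2/t}.
\]
Thus $\av v_t\ge\frac14\delta^2e^{-8/t_1}$ for all $t\in[t_1/2,t_1]$. This contradicts Proposition~\ref{prop:avg}, with $\tau=t_1$, if $\eps$ is smaller than an absolute constant.
\end{proof}

The restriction on $y$ is removed by a continuity argument.

\begin{lemma}\label{lem:nondeg}
Assume that $|\nabla u|\ge\frac34$ in $\Omega\cap\{d<2u\}$. Then $d<2u$ in all of $\Omega$.
\end{lemma}

\begin{proof}
For $y\in\Omega$, let $\sigma_y$ be the trajectory of $-\nabla u/|\nabla u|^2$ starting at $y$, so that $u(\sigma_y(s))=u(y)-s$. Call $y$ \emph{good} if $\sigma_y$ is defined on $[0,u(y)]$, ends on $\Gamma$, and satisfies $|\nabla u|>\frac23$ along the way. The vector field is smooth up to $\Gamma$ and transversal to it. So the good points form an open set, which contains all points of $\Omega$ in some neighborhood of $\Gamma$.

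From any point of a good trajectory, the remaining length is at most $\frac32u$. Thus $d\le\frac32u$ along it and, by assumption, $|\nabla u|\ge\frac34$ along it. Now let $y_k$ be good points with $y_k\to y\in\Omega$. Their trajectories are uniformly Lipschitz. A subsequence converges to a trajectory from $y$, along which $|\nabla u|\ge\frac34$, and which ends on $\partial\Omega$.

In case (E), this shows that $y$ is good. The good points then form an open and closed subset of $\Omega$ that meets every component, so every point is good.

In case (C), we must keep the trajectories away from the vertex, which we place at the origin. Let $\Omega':=\{0<u<\frac23|x|\}$. In $\Omega\setminus\Omega'$ we have $d\le|x|\le\frac32u$, and there is nothing to prove. Along a good trajectory, using $x\cdot\nabla u=u$,
\[
\frac d{ds}\Big(|x|^2-\frac94u^2\Big)=2u\Big(\frac94-\frac1{|\nabla u|^2}\Big)\ge0.
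\]
So, if the limit point $y$ is in $\Omega'$, the limit trajectory does not end at the vertex, and $y$ is good. It remains to see that every component of $\Omega'$ has a boundary point on $\Gamma$. Otherwise the restriction of $u$ to $\Sph^{n-1}$ would have a positive local minimum in that component. This is impossible, because $\Delta_{\Sph^{n-1}}u=-(n-1)u<0$ there.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:min}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps_0$ be given by Lemma~\ref{lem:pointwise}. By that lemma and Lemma~\ref{lem:nondeg}, $v\le10^{-3}$ in all of $\Omega$. By Theorem~\ref{thm:grad}, $u$ is affine, with unit slope, on each component of $\Omega$. Each component is therefore a half-space. There is only one of them, since $\theta(u)<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
We use the following standard facts about minimizers; see \cite{AC81,Wei99,Vel23}.
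\begin{itemize}
\item Every blow-up at a free boundary point is a nonzero one-homogeneous minimizer, whose density equals the density of $\{u>0\}$ at that point.
\item If a blow-up is a half-space solution, then the free boundary is smooth near the point.
\item The density of a one-homogeneous minimizer at a free boundary point $y\ne0$ is at most its density at the origin. Its blow-ups at $y$ are invariant in the direction of $y$, and come from minimizers in one dimension less.
\end{itemize}
Suppose that $x_0$ is a singular point. Blowing up repeatedly at singular points other than the vertex, we reach a one-homogeneous minimizer in some $\R^k$, $2\le k\le n$, which is singular at the origin and only there. It is a global solution of type (C), it is not a half-space solution, and its density is at most $\frac12+\eps_0$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\section{Minimal submanifolds}\label{sec:minimal}

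The goal of this section is to prove Theorem~\ref{thm:minimal}. As before, we average against a Gaussian at the scale of the largest curvature. Since there is no boundary, the derivative of the monotone quantity can now be bounded from below directly.

Let $M^m\subset\R^N$ be a minimal submanifold with $0\in M$, and let $A$ be its second fundamental form. We assume that $\Theta(M)<2$, as otherwise there is nothing to prove. By the monotonicity formula, $M$ is then embedded, and $|M\cap B_r(x)|\le\Theta(M)\omega_mr^m$ for all $x$ and $r$. We now write
\[
\rho_t:=(2\pi t)^{-m/2}e^{-|x|^2/2t},\qquad\av f:=\int_Mf\rho_t,\qquad J:=x^\perp,
\]
and
\[
a(t):=\av{|A|^2},\qquad G(t):=\av{|J|^2}.
\]
We use Simons's inequality \cite{Sim68}, with the constant of Li and Li \cite{LL92}, which is valid in every codimension:
\begin{equation}\label{eq:simons}
\tfrac12\Delta|A|^2\ge-\tfrac32|A|^4.
\end{equation}

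\begin{lemma}\label{lem:ODE}
Assume either that $M$ is properly embedded without boundary and $A$ is bounded, or that $m\ge8$ and $M$ is a translate of the cone over a closed minimal submanifold of the sphere, with vertex $p\neq0$. Then $a(0+)=|A(0)|^2$, $G(0+)=0$, and
\begin{align}
\Theta(M)&=1+\int_0^\infty\frac{G(t)}{2t^2}\,dt,\label{eq:Theta}\\
a'&\ge-\tfrac32\av{|A|^4},\label{eq:a}\\
G'&\ge t\,a-2t^2\av{|A|^4}-\tfrac32\av{|A|^2|J|^2}.\label{eq:G}
\end{align}
\end{lemma}

\begin{proof}
All the integrations by parts below are justified. In the first case, the derivatives of $A$ are bounded. In the second, the integrands are $O(|x-p|^{-4})$ near the vertex. The limits at $t=0$ follow from the smoothness of $M$ at the origin.

Since $M$ is minimal, $(\partial_t-\frac12\Delta)\rho_t=\frac{|J|^2}{2t^2}\rho_t$ on $M$. This gives Huisken's formula \cite{Hui90},
\begin{equation}\label{eq:huisken}
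\frac d{dt}\av f=\frac12\av{\Delta f}+\frac1{2t^2}\av{f|J|^2}.
\end{equation}
The quantity $\av1$ tends to $1$ as $t\to0$, and to $\Theta(M)$ as $t\to\infty$. So the choice $f=1$ gives \eqref{eq:Theta}. The choice $f=|A|^2$ gives \eqref{eq:a}, by \eqref{eq:simons}.

We turn to \eqref{eq:G}. In a local orthonormal frame, let
\[
P_{ij}:=A_{ij}\cdot J,\qquad B_{ij}:=\sum_kA_{ik}\cdot A_{jk}.
\]
Then $|P|\le|A||J|$. The tensor $B$ is nonnegative with trace $|A|^2$, so $|B|\le|A|^2$. We have
\[
\nabla_i(x^T)_j=\delta_{ij}+P_{ij},\qquad\nabla_i^\perp J=-A(e_i,x^T).
\]
By the Codazzi equation and minimality, $\Div B=\frac12\nabla|A|^2$ and $\Delta^\perp J=-\sum P_{ij}A_{ij}$. Hence
\begin{equation}\label{eq:lapJ}
\tfrac12\Delta|J|^2=B(x^T,x^T)-|P|^2.
\end{equation}
For a tangent vector field $X$ we have $\av{X\cdot x^T}=t\av{\Div X}$, because $\nabla\rho_t=-x^T\rho_t/t$. We apply this first to $X=Bx^T$, and then to $X=\nabla|A|^2$:
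\[
\av{B(x^T,x^T)}=t\av{|A|^2+B:P+\tfrac12x^T\cdot\nabla|A|^2}=t\,a+t\av{B:P}+\frac{t^2}2\av{\Delta|A|^2}.
\]
Now use \eqref{eq:simons} and $t|B||P|\le\frac{t^2}2|A|^4+\frac12|A|^2|J|^2$, to get
\[
\av{B(x^T,x^T)}\ge t\,a-2t^2\av{|A|^4}-\tfrac12\av{|A|^2|J|^2}.
\]
Together with \eqref{eq:lapJ} and \eqref{eq:huisken} for $f=|J|^2$, this proves \eqref{eq:G}.
\end{proof}

Finally, we can give:

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
\noindent{\bf Step 1. Proof of (a).}
We may assume that $\Theta(M)<2$. Then $M$ is not a union of planes, so $A\not\equiv0$.

We first reduce to the case $|A|\le1=|A(0)|$. For large $j$, let $x_j$ maximize $(j-|x|)|A(x)|$ on $M\cap B_j$, and let $M_j:=|A(x_j)|(M-x_j)$. The maximum tends to infinity with $j$. So the curvature of $M_j$ is $1$ at the origin, and at most $1+o(1)$ on compact sets. The area ratios of $M_j$ are bounded by $\Theta(M)<2$. A subsequence therefore converges smoothly, with multiplicity one, to a properly embedded minimal submanifold with $|A|\le1=|A(0)|$ and density at most $\Theta(M)$. We replace $M$ by this limit.

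By \eqref{eq:a}, $a(t)\ge e^{-3t/2}$. By \eqref{eq:G},
\[
G'+\tfrac32G\ge t(1-2t)\,a\ge t(1-2t)e^{-3t/2}\qquad\text{for }0<t\le\tfrac12.
\]
Hence $G(t)\ge e^{-3t/2}\big(\frac12t^2-\frac23t^3\big)$ in this range, and \eqref{eq:Theta} gives
\[
\Theta(M)-1\ge\int_0^{1/2}\Big(1-\frac{3t}2\Big)\Big(\frac14-\frac t3\Big)\,dt=\frac{11}{192}.
\]

\medskip
\noindent{\bf Step 2. Proof of (b).}
By \cite{CLY84}, (b) holds with a positive constant depending only on $k$. So we may assume $m:=k+1\ge8$, and also $|\Sigma|<2|\Sph^k|$.

Let $\kappa:=\max_\Sigma|A_\Sigma|>0$. In the sphere, \eqref{eq:simons} holds with the additional term $k|A_\Sigma|^2$ on the right. Evaluating it at a maximum point, we get $\kappa^2\ge\frac23k\ge\frac m2$.

Let $M$ be the cone over $\Sigma$, so that $\Theta(M)=|\Sigma|/|\Sph^k|$. If $r$ is the distance to the vertex $p$, then $|A|\le\kappa/r$, with equality along some ray. We take as origin the point of this ray with $r=\kappa$. Then $|A(0)|=1$ and $|J|=|p^\perp|\le\kappa$.

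Outside $K:=M\cap\{r<\kappa/2\}$ we have $|A|\le2$. In $K$ we have $|x|\ge\kappa/2$ and $|A|^4+|A|^2|J|^2\le2\kappa^2(\kappa/r)^4$. Moreover,
\[
\int_K\Big(\frac\kappa r\Big)^4=\frac{16\,m}{m-4}\,|K|\le64\,\omega_m\Big(\frac\kappa2\Big)^m\le64\,(4\pi t)^{m/2}e^{\kappa^2/16t}.
\]
The last inequality is obtained by integrating $e^{-|y|^2/4t}$ over the ball of radius $\kappa/2$ in $\R^m$. Since $2^{m/2}\le e^{\kappa^2}$ and $\kappa\ge1$, we deduce that, for $t\le\frac1{32}$,
\[
\int_K\big(|A|^4+|A|^2|J|^2\big)\rho_t\le128\,\kappa^2\,2^{m/2}e^{-\kappa^2/16t}\le128\,\kappa^2e^{-\kappa^2/32t}\le Ct^2.
\]
Recalling that $\av1\le\Theta(M)<2$, we obtain $\av{|A|^4}\le C$ and $\av{|A|^2|J|^2}\le4G+Ct^2$. Then \eqref{eq:a} gives $a\ge1-Ct$, and \eqref{eq:G} gives
\[
G'+6G\ge t-Ct^2.
\]
Therefore $G(t)\ge t^2/4$ for $t\le c$, with $c$ absolute. By \eqref{eq:Theta}, $\Theta(M)\ge1+c/8$. This proves (b), and we fix $\eps_1\le\frac12$ accordingly.

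\medskip
\noindent{\bf Step 3. Proof of (c).}
Suppose that there is a singular point of density less than $1+\eps_1$. By Allard's theorem \cite{All72}, no tangent cone there is a plane of multiplicity one. By Federer's dimension reduction (see \cite{Sim83}), we obtain a stationary integral cone $C_0$, of density less than $1+\eps_1$, which is singular at its vertex and only there.

If $\dim C_0=1$, then $C_0$ has at least three rays, counted with multiplicity, and its density is at least $\frac32$. If $\dim C_0\ge2$, then its link is a closed minimal submanifold of the sphere. The link is connected and has multiplicity one, because the density is less than $2$. It is not totally geodesic, because $C_0$ is singular. This contradicts (b).

For the boundary of a perimeter minimizing set, $C_0$ is a minimizing hypercone with an isolated singularity. By Hardt and Simon \cite{HS85}, it is the tangent cone at infinity of a smooth, properly embedded minimal hypersurface. By (a), its density is at least $1+\frac{11}{192}$.
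\end{proof}

\end{document}
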